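\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,lmodern}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\N{\mathbb{N}}
\def\D{\mathbb{D}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\X{\mathbb{X}}
\def\ee{\mathcal{E}}
\def\nn{\mathcal{N}}
\def\ve{\varepsilon}
\def\dd{\mathrm{d}}
\def\Vol{\mathrm{Vol}}
\def\rem{\noindent{\bf Remark. }}

\title{The Brownian disk viewed from several boundary points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Le Gall gave a construction of the free Brownian disk in which distances from one boundary point evolve along the boundary as the norm of a five-dimensional Brownian bridge. We show that the bridge itself describes the boundary metric: the distances along a family of chords have the same joint law as the Euclidean distances between the corresponding points of the bridge if and only if no two chords cross. When the disk is weighted by an exponential of its volume, the same statement holds with $\R^5$ replaced by five-dimensional hyperbolic space. These results come from a construction of the disk, for any triangulation of a finite set of boundary points, by gluing conditionally independent pieces along geodesics. We also obtain the law of the volume of a geodesic triangle given its side lengths.
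\end{abstract}

\tableofcontents

\section{Introduction}

Brownian disks are the scaling limits of random planar maps with a boundary \cite{Bet,BM}. They have several constructions from forests of labeled trees, in each of which the labels measure the distance to one set. This set may be an interior point \cite{Bet,BM}, the whole boundary \cite{Disks}, a boundary point \cite{LG} or a boundary arc \cite{LGR,LGR2}. Our starting point is the third construction, due to Le Gall \cite[Theorem 15]{LG}. Consider a free Brownian disk with perimeter $L$, let $(\Gamma(t))_{0\le t\le L}$ be its boundary curve, and write $d(s,t)$ for the distance between $\Gamma(s)$ and $\Gamma(t)$. Le Gall's theorem shows that $(d(0,t))_{0\le t\le L}$ is $\sqrt3$ times a five-dimensional Bessel bridge. The other distances $d(s,t)$ are only given as infima over chains of points, and, to our knowledge, even the joint law of the three distances between three boundary points has not been determined. The purpose of this article is to extend the construction to any number of boundary points and to identify the joint law of distances between them.

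Let us describe the results. Let $\beta$ be $\sqrt3$ times a Brownian bridge from $0$ to $0$ in $\R^5$, with duration $L$. Call a pair $\{s,t\}$ of distinct points of the circle $\R/L\mathbb Z$ a chord, and let $\mathcal C$ be a deterministic family of chords. We prove in Theorem \ref{main} that
\begin{equation}\label{identity}
\big(d(s,t)\big)_{\{s,t\}\in\mathcal C}\ \overset{\rm(d)}{=}\ \big(|\beta_s-\beta_t|\big)_{\{s,t\}\in\mathcal C}
\end{equation}
\emph{if and only if no two chords of $\mathcal C$ cross}. Le Gall's Bessel bridge is the case where all chords have a common endpoint. As a first new case, if three points divide the boundary into arcs of lengths $\ell_1,\ell_2,\ell_3$, their mutual distances have the density
$$\frac{2}{729\pi}\Big(\frac{L}{\ell_1\ell_2\ell_3}\Big)^{5/2}\,abc\,\mathcal A(a,b,c)^2\,
\exp\Big(-\frac{a^2}{6\ell_1}-\frac{b^2}{6\ell_2}-\frac{c^2}{6\ell_3}\Big),$$
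where $\mathcal A(a,b,c)$ is the area of the Euclidean triangle with sides $a,b,c$. Theorem \ref{main} also takes the volume into account. If the law of the disk is weighted by $\exp(-\mu\,\Vol)$, then \eqref{identity} remains true, for the same families $\mathcal C$, when $\R^5$ is replaced by the five-dimensional hyperbolic space of curvature $-\sqrt{2\mu}$.

These identities follow from a construction of the whole metric space (Theorem \ref{construction}). Take $n$ points on the circle and triangulate the polygon that they span. Give each chord $\{s,t\}$ of the triangulation the length $|\beta_s-\beta_t|$. Between each side of the polygon and the circle, place a ``cap'', built from a labeled forest as in \cite{LG}, whose labels are distances from an endpoint of that side. In each face, place a ``Brownian triangle'', whose law depends only on its three side lengths. If these pieces are chosen independently given $\beta$, their gluing is a free Brownian disk. The construction of \cite{LG} is the degenerate case of one point and one cap. The Brownian triangle is defined here by a conditioning, and we do not give a coding of it by labeled trees. We do find the Laplace transform of its volume, whose mean is $\frac2{15}\mathcal A(a,b,c)^2$.

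The proof uses no discrete approximation. We first show that the geodesic between two boundary points cuts the disk into two caps, which are independent given the length of the geodesic. Applying this to the three sides of a triangle, we find that its law is a fixed measure multiplied by three explicit factors, one for each boundary arc. The theorem of \cite{LG} gives the joint law of two of the side lengths. By varying the length of the arc facing the third side, we obtain an integral transform of the unknown measure, and this transform is injective.

Several ingredients have a history. Cutting along geodesics is the idea of the slice decompositions of \cite{BG3,Uniqueness,BM}, and caps are close relatives of the composite slices of \cite{BM2}. To prove that geodesics between boundary points are unique, we adapt Bettinelli's entrapment argument \cite{Bet2}. Bouttier and Guitter computed the law of the distance between two boundary points of a large quadrangulation \cite{BG3}, and the law of the distances between three points of a quadrangulation of the sphere \cite{BG1,BG2}. Up to normalization, the function $Y_\kappa$ in \eqref{Y} below is a scaling function from the latter computation, and related maps with three geodesic sides are counted in \cite{BGM}. In our argument $Y_\kappa$ arises as a Jacobian in five-dimensional geometry.

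Section \ref{sec:prelim} fixes the notation. Section \ref{sec:loops} contains the calculations that we need about Brownian motion in dimension five. In Section \ref{sec:disk}, we define caps and recall the relevant properties of the Brownian disk. Section \ref{sec:cut} studies the effect of cutting along one geodesic. The main theorems are stated and proved in Section \ref{sec:main}, and Section \ref{sec:half} gives an application to the Brownian half-plane.

\section{Preliminaries}\label{sec:prelim}

Throughout the article, $\kappa\ge0$ is a parameter, and we set
$$\mu:=\frac{\kappa^4}{2},\qquad S(x):=\frac{\sinh(\kappa x)}{\kappa}.$$
Expressions involving $\kappa$ are extended to $\kappa=0$ by continuity, so that $S(x)=x$ in that case.

\subsection{Snake trajectories}

We follow \cite[Section 2.1]{LG}. A snake trajectory $\omega$ has a duration $\sigma(\omega)$ and codes a rooted compact $\R$-tree $\mathcal T_\omega$, with a contour exploration indexed by $[0,\sigma(\omega)]$ and continuous labels $(\lambda_u(\omega))_{u\in\mathcal T_\omega}$ that vanish at the root. The minimal label is $W_*(\omega)$. Under the excursion measure $\N_0$, the tree is coded by a Brownian excursion under It\^o's measure, normalized to give mass $1/(2\ve)$ to excursions of height larger than $\ve$, and the labels form a Brownian motion indexed by the tree. For $x>0$, we have
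\begin{equation}\label{snake}
\N_0\Big(1-\mathbf 1_{\{W_*>-x\}}\,e^{-\mu\sigma}\Big)=\frac{\kappa^2}{2}+\frac{3}{2S(x)^2}.
\end{equation}
See \cite[Section 2.1]{LG} for $\kappa=0$ and \cite[Lemma 7]{Delmas} for $\kappa>0$.

\subsection{Decorated metric spaces and triangulations}

A decorated space is a compact metric space with a finite measure, always denoted by $\Vol$, and finitely many continuous curves. Such spaces are considered up to isomorphism, with the Gromov--Hausdorff--Prokhorov-uniform topology of \cite{GM}. A geodesic is an isometric embedding of an interval, and we use the same symbol for a geodesic and its range. Suppose that $(X_1,d_1)$ and $(X_2,d_2)$ carry geodesics $\eta_1,\eta_2$ indexed by the same interval. Their \emph{gluing} is obtained by identifying $\eta_1(y)$ with $\eta_2(y)$ for every $y$, adding the measures, keeping the metrics on $X_1$ and $X_2$, and putting $u\in X_1$ and $v\in X_2$ at distance $\min_y\{d_1(u,\eta_1(y))+d_2(\eta_2(y),v)\}$.

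Two chords of $\R/L\mathbb Z$ \emph{cross} if their four endpoints are distinct and alternate around the circle. Let $n\ge2$ and $0=t_1<\dots<t_n<t_{n+1}=L$. A \emph{triangulation} $\tau$ with vertices $t_1,\dots,t_n$ is a maximal non-crossing family of chords between these points. It contains the sides $e_i:=\{t_i,t_{i+1}\}$, and we set $\ell_i:=t_{i+1}-t_i$. When $n=2$, there is a single chord $e_1=e_2$. A \emph{face} is a triple of vertices $r<s<t$ that are pairwise joined by chords of $\tau$.

Every finite non-crossing family is contained in a triangulation. If $n\ge3$, there is a face of the form $(t_{i-1},t_i,t_{i+1})$ with $2\le i\le n-1$, which we call an \emph{ear}. Deleting its middle vertex leaves a triangulation with $n-1$ vertices.

\section{Brownian loops in dimension five}\label{sec:loops}

Let $\X_\kappa$ be the complete simply connected five-dimensional manifold of constant curvature $-\kappa^2$, so that $\X_0=\R^5$. Write $\rho$ for its distance and fix a point $o\in\X_\kappa$. Brownian motion in $\X_\kappa$ will always have generator $\frac32\Delta$. We denote its transition density by $p^\kappa_\ell(\rho(z,z'))$. The \emph{Brownian loop} of duration $L$ is the bridge $(\beta_t)_{0\le t\le L}$ of this process from $o$ to $o$.

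Let $c_5=8\pi^2/3$ be the area of the unit sphere of $\R^5$. The classical formula for the heat kernel in odd dimensions (see \cite{GN}) gives
\begin{align}
q^\kappa_\ell(x)&:=c_5\,e^{5\kappa^2\ell}S(x)^2\,p^\kappa_\ell(x)
=\frac{c_5\,e^{-\kappa^2\ell}}{(6\pi\ell)^{5/2}}\;e^{-x^2/(6\ell)}\Big(x^2+3\ell\big(\kappa x\coth(\kappa x)-1\big)\Big),\label{q}\\
Z^\kappa_L&:=c_5\,e^{5\kappa^2L}\,p^\kappa_L(0)=\frac{c_5\,e^{-\kappa^2L}}{(6\pi L)^{5/2}}\,(1+\kappa^2L).\nonumber
\end{align}
If $a,b,c>0$ satisfy the triangle inequalities and $h=(a+b+c)/2$, we set
\begin{equation}\label{Y}
Y_\kappa(a,b,c):=3\,\frac{S(h)\,S(h-a)\,S(h-b)\,S(h-c)}{S(a)\,S(b)\,S(c)},
\end{equation}
and otherwise we set $Y_\kappa(a,b,c):=0$. The next lemma is a five-dimensional version of a familiar computation for the diagonals of random polygons in $\R^3$ (compare \cite{CS}).

\begin{lemma}\label{loop}
Let $\beta$ be the Brownian loop of duration $L$ in $\X_\kappa$ and let $\tau$ be a triangulation. The vector $(\rho(\beta_s,\beta_t))_{\{s,t\}\in\tau}$ has density
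\begin{equation}\label{density}
(x_e)_{e\in\tau}\longmapsto\frac1{Z^\kappa_L}\ \prod_{i=1}^n q^\kappa_{\ell_i}(x_{e_i})
\prod_{\text{faces }(r,s,t)}Y_\kappa\big(x_{\{r,s\}},x_{\{s,t\}},x_{\{r,t\}}\big).
\end{equation}
\end{lemma}

\begin{proof}
For $n=2$, the density is $c_5S(x)^4p^\kappa_{\ell_1}(x)p^\kappa_{\ell_2}(x)/p^\kappa_L(0)$, in agreement with \eqref{density}.

Next fix $u,v\in\X_\kappa$ at distance $c>0$. For $z\in\X_\kappa$, let $a=\rho(u,z)$ and $b=\rho(z,v)$, and let $\theta$ be the angle at $u$ in the triangle $uvz$. In the coordinates $(a,\theta)$, the volume measure becomes $2\pi^2S(a)^4\sin^3\theta\,\dd a\,\dd\theta$. The law of cosines gives $S(b)\,\dd b=S(a)S(c)\sin\theta\,\dd\theta$ for fixed $a$, as well as
$$S(a)S(c)(1-\cos\theta)=2S(h-a)S(h-c),\qquad S(a)S(c)(1+\cos\theta)=2S(h)S(h-b).$$
Hence the image of the volume measure under $z\mapsto(a,b)$ is
$c_5\,Y_\kappa(a,b,c)\,S(a)^2S(b)^2S(c)^{-2}\,\dd a\,\dd b$.

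Let $(r,s,t)$ be an ear of $\tau$. Condition on the values of $\beta$ at all vertices other than $s$, and take $u=\beta_r$, $v=\beta_t$. Then $\beta_s$ has density $p^\kappa_{s-r}(a)p^\kappa_{t-s}(b)/p^\kappa_{t-r}(c)$ with respect to the volume measure. So the pair $(\rho(\beta_r,\beta_s),\rho(\beta_s,\beta_t))$ has conditional density
\begin{equation}\label{ear}
(a,b)\longmapsto Y_\kappa(a,b,c)\,\frac{q^\kappa_{s-r}(a)\,q^\kappa_{t-s}(b)}{q^\kappa_{t-r}(c)}.
\end{equation}
The lemma follows by induction on $n$.
\end{proof}

Write $R^\kappa_t$ for the distance from $o$ at time $t$ of Brownian motion in $\X_\kappa$ started at $o$. In particular, $R^0$ is $\sqrt3$ times a five-dimensional Bessel process. Set
$$\varphi(x):=\frac{S(x)^2}{x^2},\qquad V(x):=\kappa^2+\frac{3}{S(x)^2}-\frac3{x^2}.$$
Both functions extend continuously to $[0,\infty)$, and $V$ is bounded.

\begin{lemma}\label{girsanov}
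For every $\ell>0$ and every nonnegative measurable function $F$ of a path on $[0,\ell]$,
$$\E\Big[F(R^0)\,\varphi(R^0_\ell)\exp\Big(-\int_0^\ell V(R^0_t)\,\dd t\Big)\Big]=e^{5\kappa^2\ell}\,\E[F(R^\kappa)].$$
\end{lemma}

\begin{proof}
View $\varphi$ as a smooth radial function on $\R^5$. Since $(S^2)''=2+4\kappa^2S^2$,
$$\frac32\,\frac{\Delta\varphi}{\varphi}=\frac32\Big(\frac{(S^2)''}{S^2}-\frac2{x^2}\Big)=V+5\kappa^2.$$
Let $B$ be Brownian motion in $\R^5$ with $R^0=|B|$. By It\^o's formula, $\varphi(R^0_\ell)\exp(-\int_0^\ell(V(R^0_t)+5\kappa^2)\dd t)$ is the stochastic exponential of $\int\nabla\log\varphi(B)\cdot\dd B$. This is a martingale because $\nabla\log\varphi$ is bounded. After the corresponding change of measure, $R^0$ has diffusion coefficient $\sqrt3$ and drift $6/x+3\varphi'/\varphi=6S'/S$. This is the equation satisfied by $R^\kappa$. The drift is nonincreasing, so the equation has a unique solution that starts at $0$ and is positive at positive times.
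\end{proof}

\begin{lemma}\label{injective}
Let $\nu_1,\nu_2$ be measures on a bounded interval $(0,K]$. If
$\int q^\kappa_\ell\,\dd\nu_1=\int q^\kappa_\ell\,\dd\nu_2<\infty$ for every $\ell>0$, then $\nu_1=\nu_2$.
\end{lemma}

\begin{proof}
By \eqref{q}, the measures $x^2\nu_j(\dd x)$ are finite. Let $\nu$ be the image of their difference under $x\mapsto x^2$. Define a bounded function $g$ by $g(x^2)=(\kappa x\coth(\kappa x)-1)/(2x^2)$, and set $G(y)=\int_{(0,y]}g\,\dd\nu$. With $\theta=1/(6\ell)$, the assumption reads
$$0=\int e^{-\theta y}\Big(1+\frac{g(y)}\theta\Big)\nu(\dd y)=\int_0^\infty e^{-\theta y}\,\big(\nu(\dd y)+G(y)\,\dd y\big)$$
for every $\theta>0$. Hence $\nu(\dd y)=-G(y)\dd y$, and $G(y)=-\int_0^yg(z)G(z)\dd z$. Gronwall's lemma gives $G=0$, so $\nu=0$.
\end{proof}

\section{Caps and the free Brownian disk}\label{sec:disk}

Let $\ell>0$ and $x\ge0$, and let $(f(t))_{0\le t\le\ell}$ be distributed as $R^0$ conditioned on $R^0_\ell=x$. Given $f$, let $\nn=\sum_i\delta_{(s_i,\omega_i)}$ be a Poisson measure with intensity
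$$2\,\mathbf 1_{[0,\ell]}(t)\,\mathbf 1_{\{W_*(\omega)>-f(t)\}}\,\dd t\,\N_0(\dd\omega).$$
Graft each tree $\mathcal T_{\omega_i}$ on the segment $[0,\ell]$ at $s_i$. Give the label $f(t)$ to $t\in[0,\ell]$ and the label $f(s_i)+\lambda_u(\omega_i)$ to $u\in\mathcal T_{\omega_i}$. Let $\Sigma=\sum_i\sigma(\omega_i)$. Running through the contours of the trees from left to right yields a continuous exploration $(\ee_r)_{0\le r\le\Sigma}$ of this forest \cite[Section 4]{LG}. We write $\Lambda_r$ for the label of $\ee_r$. The function $\Lambda$ is continuous and nonnegative, with $\Lambda_0=0$ and $\Lambda_\Sigma=x$.

For $r,r'\in[0,\Sigma]$, set
$$D^\circ(r,r'):=\Lambda_r+\Lambda_{r'}-2\min_{[r\wedge r',\,r\vee r']}\Lambda .$$
Let $D$ be the largest pseudo-metric on $[0,\Sigma]$ that is bounded above by $D^\circ$ and vanishes whenever $\ee_r=\ee_{r'}$. Equivalently, $D(r,r')$ is the infimum of the costs of finite chains from $r$ to $r'$, where a step $(u,u')$ is free if $\ee_u=\ee_{u'}$ and costs $D^\circ(u,u')$ otherwise. Let $\Pi$ be the projection from $[0,\Sigma]$ onto the quotient metric space, whose metric is still denoted by $D$. The measure $\Vol$ is the image of Lebesgue measure under $\Pi$. The curve $\Gamma$ is defined on $[0,\ell]$ by $\Gamma(t)=\Pi(r)$ whenever $\ee_r=t$.

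We have $D(r,r')\ge|\Lambda_r-\Lambda_{r'}|$ and $D(0,r)=\Lambda_r$, so labels are distances from $\Gamma(0)$. For $0\le y\le\Lambda_r$, set
$$g_r(y):=\max\{u\le r:\Lambda_u=y\},\qquad\gamma_r(y):=\Pi(g_r(y)).$$
Since $\Lambda\ge y$ on $[g_r(y),r]$, we have $D^\circ(g_r(y),g_r(y'))=|y-y'|$, and $\gamma_r$ is a geodesic from $\Gamma(0)$ to $\Pi(r)$. For the same reason, if $u\le r\le u'$ and $y=\min_{[u,u']}\Lambda$, then
\begin{equation}\label{split}
D^\circ(u,g_r(y))=\Lambda_u-y,\qquad D^\circ(g_r(y),u')=\Lambda_{u'}-y,
\end{equation}
and these two quantities add up to $D^\circ(u,u')$.

\begin{definition}
The cap with arc length $\ell$ and chord length $x$ is the quotient space $[0,\Sigma]/\{D=0\}$, decorated with $\Vol$, the curve $\Gamma$ and the geodesic $\gamma_\Sigma$. Its law is denoted by $Q_{\ell,x}$.
\end{definition}

When $\ell=L$ and $x=0$, we write $\D$ for this space and $\P_L$ for the underlying probability measure. We then extend $\Gamma$ to an $L$-periodic function and set $d(s,t):=D(\Gamma(s),\Gamma(t))$. The metric on $\D$ is the one in \cite[Section 6]{LG}: the definition given there also uses intervals of the exploration that wrap around the origin, but these contain the label $0$ and can be ignored. We will use the following known results.

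\begin{itemize}
\item[(P1)] Under $\P_L$, $(\D,D,\Vol,\Gamma(0))$ is a free Brownian disk with perimeter $L$, pointed at a uniform boundary point. This is \cite[Theorem 15]{LG}, combined with scaling.

\item[(P2)] The space $\D$ is a.s.\ homeomorphic to the closed unit disk \cite{Bet}. Its boundary has zero volume and is the range of $\Gamma$. For every fixed $s$, replacing $\Gamma$ by $\Gamma(s+\cdot)$ does not change the law of $(\D,D,\Vol,\Gamma)$. See \cite[Section 4]{LG} and \cite[Section 1.2]{MD}.

\item[(P3)] Almost surely, for $\Vol$-almost every $z\in\D$, there is only one geodesic between $z$ and $\Gamma(0)$, and any two nonconstant geodesics started at $z$ have a common initial segment.
\end{itemize}
For (P3), Bettinelli \cite[Theorem 3(i) and Proposition 4]{Bet2} proves the second assertion for disks with fixed volume, and shows that all but countably many boundary points are joined to a typical point $z$ by a single geodesic. The free disk is a mixture of disks with fixed volume \cite[Section 1.5]{BM}, and $\Gamma(0)$ is sampled from an atomless measure on its boundary. So (P3) follows from Fubini's theorem.

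The hyperbolic space enters through the next lemma.

\begin{lemma}\label{volume}
{\rm(i)} For $\ell,x>0$, the total volume $\Sigma$ of a cap satisfies $Q_{\ell,x}(e^{-\mu\Sigma})=q^\kappa_\ell(x)/q^0_\ell(x)$.

\noindent{\rm(ii)} If $\beta$ is the Brownian loop of duration $L$ in $\X_\kappa$, then, for every measurable $F\ge0$,
$$Z^0_L\;\E_L\Big[F\big((d(0,t))_{0\le t\le L}\big)\,e^{-\mu\Vol(\D)}\Big]=Z^\kappa_L\;\E\Big[F\big((\rho(o,\beta_t))_{0\le t\le L}\big)\Big].$$
\end{lemma}

\begin{proof}
Subtracting from \eqref{snake} the same formula with $\kappa=0$, we get $2\,\N_0(\mathbf 1_{\{W_*>-x\}}(1-e^{-\mu\sigma}))=V(x)$. The exponential formula for Poisson measures then gives
\begin{equation}\label{condvol}
\E[e^{-\mu\Sigma}\mid f]=\exp\Big(-\int_0^\ell V(f(t))\,\dd t\Big).
\end{equation}
The density of $R^\kappa_\ell$ is $c_5S(x)^4p^\kappa_\ell(x)$. So Lemma \ref{girsanov}, applied to functions of the endpoint, shows that
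$$x^4p^0_\ell(x)\,\varphi(x)\,Q_{\ell,x}(e^{-\mu\Sigma})=e^{5\kappa^2\ell}S(x)^4p^\kappa_\ell(x)$$
for almost every $x$, and then for every $x>0$ by continuity. This is (i).

For (ii), recall that $d(0,\cdot)=f$. We may assume that $F$ depends only on the path up to a time $t<L$. On $[0,t]$, the law of $f$ has density $p^0_{L-t}(R^0_t)/p^0_L(0)$ with respect to that of $R^0$. Given this part of the path, $(f(L-u))_{u\le L-t}$ is distributed as $R^0$ conditioned to end at $f(t)$. By \eqref{condvol} and (i), the left-hand side in (ii) is
$$c_5\,e^{5\kappa^2(L-t)}\,\E\Big[F(R^0)\,e^{-\int_0^tV(R^0_u)\dd u}\,\varphi(R^0_t)\,p^\kappa_{L-t}(R^0_t)\Big].$$
By Lemma \ref{girsanov}, this equals $c_5e^{5\kappa^2L}\,\E[F(R^\kappa)\,p^\kappa_{L-t}(R^\kappa_t)]$, which is the right-hand side.
\end{proof}

\section{Cutting the disk along a geodesic}\label{sec:cut}

In this section we argue under $\P_L$. Fix $t\in(0,L)$. Almost surely no tree is grafted at $0$ or $t$, and there is a unique time $m$ such that $\ee_m=t$. For $r\in[0,\Sigma]$, let $J(r)$ be the closed time interval during which the grafted tree containing $\ee_r$ is explored. If there is no such tree, take $J(r)=\{r\}$.

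\begin{lemma}\label{chains}
{\rm(i)} If $0\le r_1<r_2\le\Sigma$, the intersection of $\Pi([r_1,r_2])$ and $\Pi([0,r_1]\cup[r_2,\Sigma])$ is contained in the compact set
$H:=\gamma_{r_1}\cup\gamma_{r_2}\cup\Pi(J(r_1))\cup\Pi(J(r_2))$.

\noindent{\rm(ii)} On $[0,m]$, $D$ coincides with the pseudo-metric $D_1$ constructed from the restrictions of $f$ and $\nn$ to $[0,t]$.
\end{lemma}

\begin{proof}
(i) A chain from $r\in[r_1,r_2]$ to $r'\in[0,r_1]\cup[r_2,\Sigma]$ has a step $(u,u')$ such that $r_j$ lies weakly between $u$ and $u'$, for $j=1$ or $2$. If this step is free, then $u\in J(r_j)$. Otherwise, \eqref{split} allows us to insert a point $g_{r_j}(y)$ between $u$ and $u'$ without increasing the cost. In both cases the cost is at least the distance from $\Pi(r)$ to $H$. Hence $D(r,r')=0$ implies $\Pi(r)\in H$.

(ii) Clearly $D\le D_1$ on $[0,m]$. For the converse, define $\psi:[0,\Sigma]\to[0,m]$ by $\psi(r)=r$ if $r\le m$, and $\psi(r)=g_m(\Lambda_r\wedge\Lambda_m)$ if $r>m$. Set $D_2(r,r'):=D_1(\psi(r),\psi(r'))$. If $\ee_r=\ee_{r'}$, then $r$ and $r'$ have the same label and lie on the same side of $m$, so $D_2(r,r')=0$.

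We claim that $D_2\le D^\circ$. This is clear if $r,r'\le m$. If $r,r'>m$, then $D_2(r,r')\le|\Lambda_r-\Lambda_{r'}|$. If $r\le m<r'$, set $y=\min_{[r,r']}\Lambda$ and use \eqref{split} to get
$$D_2(r,r')\le D^\circ(r,g_m(y))+D^\circ(g_m(y),\psi(r'))=(\Lambda_r-y)+(\Lambda_{r'}\wedge\Lambda_m-y)\le D^\circ(r,r').$$
The maximality of $D$ now gives $D_2\le D$, and $D_2=D_1$ on $[0,m]$.
\end{proof}

\begin{lemma}\label{unique}
Almost surely, $\gamma_m$ is the only geodesic from $\Gamma(0)$ to $\Gamma(t)$, and $\Vol(\gamma_m)=0$.
\end{lemma}

\begin{proof}
By (P3), $\Vol$-almost no point is interior to a geodesic. The endpoints of $\gamma_m$ lie on the boundary, so $\Vol(\gamma_m)=0$.

Set $x=f(t)$ and let $\ve\in(0,x)$. We can choose $r_1<m<r_2$ such that:
\begin{itemize}
\item[(a)] $\Lambda>x-\ve$ on $[r_1,r_2]$;
\item[(b)] $\Lambda>x$ on $J(r_1)\cup J(r_2)$;
\item[(c)] for $j=1,2$, $\gamma_{r_j}$ is the only geodesic from $\Gamma(0)$ to $\Pi(r_j)$.
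\end{itemize}
Indeed, $f$ a.s.\ takes values larger than $x$ arbitrarily close to $t$ on both sides. Since $\N_0(W_*>-\delta)=\infty$ for every $\delta>0$, there are trees grafted arbitrarily close to $t$, on both sides, all of whose labels exceed $x$. By (P3), almost every time in the exploration of such a tree satisfies (c). Property (a) holds if the two trees are close enough to $t$.

Let $\eta:[0,x]\to\D$ be a geodesic from $\Gamma(0)$ to $\Gamma(t)$. The label of $\eta(y)$ is $y$. Thus $\eta(x)$ belongs to $\Pi([r_1,r_2])$ and, by (a), $\eta(x-\ve)$ does not. By connectedness, there is $y\in[x-\ve,x]$ such that $\eta(y)$ lies in the intersection considered in Lemma \ref{chains}(i). By (b), we must have $\eta(y)=\gamma_{r_j}(y)$ for $j=1$ or $2$. Following $\eta$ up to time $y$ and $\gamma_{r_j}$ afterwards gives a geodesic from $\Gamma(0)$ to $\Pi(r_j)$. By (c), $\eta=\gamma_{r_j}$ on $[0,y]$, and by (a), $\gamma_{r_j}=\gamma_m$ on $[0,x-\ve]$. Since $\ve$ is arbitrary, $\eta=\gamma_m$.
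\end{proof}

Now fix $s<t<s+L$. By Lemma \ref{unique} and (P2), there is a.s.\ a unique geodesic $\gamma_{s,t}$ from $\Gamma(s)$ to $\Gamma(t)$, and it has zero volume. Let $O_{s,t}$ be the union of the connected components of $\D\setminus\gamma_{s,t}$ that meet $\Gamma([s,t])$, and set
$$C_{s,t}:=O_{s,t}\cup\gamma_{s,t}.$$
We equip $C_{s,t}$ with the restrictions of $D$ and $\Vol$ and with the curves $(\Gamma(s+u))_{0\le u\le t-s}$ and $\gamma_{s,t}$. For the complementary arc, we write $O^*_{s,t}:=O_{t,s+L}$ and $C^*_{s,t}:=C_{t,s+L}$. These definitions involve only the decorated space $(\D,D,\Vol,\Gamma)$, and not the forest, so the re-rooting invariance in (P2) applies to them.

\begin{proposition}\label{cut}
Almost surely, $\D$ is the disjoint union of $\gamma_{s,t}$ and the two open sets $O_{s,t}$ and $O^*_{s,t}$, and $\D$ is the gluing of $C_{s,t}$ and $C^*_{s,t}$ along $\gamma_{s,t}$. Moreover, with $\ell=t-s$, we have for all measurable $F,G\ge0$,
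\begin{equation}\label{cutformula}
Z^0_L\;\E_L\big[F(C_{s,t})\,G(C^*_{s,t})\big]=\int_0^\infty\dd x\;q^0_\ell(x)\,q^0_{L-\ell}(x)\,Q_{\ell,x}(F)\,Q_{L-\ell,x}(G).
\end{equation}
\end{proposition}

\begin{proof}
By (P2), we may take $s=0$. Set $K_1=\Pi([0,m])$ and $K_2=\Pi([m,\Sigma])$. Lemma \ref{chains}(i), with $r_1=0$ and $r_2=m$, gives $K_1\cap K_2\subset\gamma_m$. Equality holds, because $\gamma_m(y)$ is also the image of the first time $r\ge m$ such that $\Lambda_r=y$. Hence $\D\setminus\gamma_m$ is the disjoint union of the open sets $K_1\setminus\gamma_m$ and $K_2\setminus\gamma_m$, and each of its components lies in one of them.

Every such component meets the boundary. Indeed, identify $\D$ with the closed unit disk. A component that avoids the unit circle would be a bounded, open and closed subset of $\R^2\setminus\gamma_m$, which is impossible since a simple arc does not separate the plane. As $\Gamma([0,t])\subset K_1$ and $\Gamma([t,L])\subset K_2$, we conclude that $C_{0,t}=K_1$ and $C^*_{0,t}=K_2$. The gluing statement follows because $\D$ is a geodesic space and every path from $K_1$ to $K_2$ meets $\gamma_m$.

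By Lemma \ref{chains}(ii) and the equality $\Vol(\gamma_m)=0$, the decorated space $C_{0,t}$ is the cap constructed from the restrictions of $f$ and $\nn$ to $[0,t]$. Since $\Lambda_\Sigma=0$, the same argument applies to the reversed exploration, and shows that $C^*_{0,t}$ is a function of the restrictions of $f$ and $\nn$ to $[t,L]$. The Markov property of $f$ implies that, given $f(t)=x$, these two spaces are independent and the first has law $Q_{t,x}$.

By (P2), $C^*_{0,t}$ has the same law as $C_{0,L-t}$. Its geodesic side has length $f(t)$, so its conditional law given $f(t)=x$ is $Q_{L-t,x}$. Finally, the density of $f(t)$ is $q^0_t\,q^0_{L-t}/Z^0_L$, by the case $n=2$ of Lemma \ref{loop}.
\end{proof}

\begin{lemma}\label{nested}
Fix $s\le s'<t'\le t<s+L$. Almost surely, $C_{s',t'}\subset C_{s,t}$, and $O_{s',t'}$ is the union of the components of $C_{s,t}\setminus\gamma_{s',t'}$ that meet $\Gamma([s',t'])$.
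\end{lemma}

\begin{proof}
Suppose that $\gamma_{s',t'}$ enters $O^*_{s,t}$. It then makes an excursion in this set between two points of $\gamma_{s,t}$. Substituting this excursion for the corresponding part of $\gamma_{s,t}$ produces a second geodesic from $\Gamma(s)$ to $\Gamma(t)$, which is impossible. So each component of $O^*_{s,t}$ avoids $\gamma_{s',t'}$. Such a component meets $\Gamma([t,s+L])\subset\Gamma([t',s'+L])$, and is therefore contained in $O^*_{s',t'}$. Taking complements gives $C_{s',t'}\subset C_{s,t}$.

In particular, the components of $\D\setminus\gamma_{s',t'}$ that meet $\Gamma([s',t'])$ lie in $C_{s,t}$. They are thus components of $C_{s,t}\setminus\gamma_{s',t'}$, and they cover $\Gamma([s',t'])\setminus\gamma_{s',t'}$. This proves the second assertion.
\end{proof}

\section{Decomposing the disk along a triangulation}\label{sec:main}

For fixed $r<s<t<r+L$, we define the geodesic triangle
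$$T_{r,s,t}:=\D\setminus\big(O_{r,s}\cup O_{s,t}\cup O_{t,r+L}\big)=C_{r,t}\setminus\big(O_{r,s}\cup O_{s,t}\big).$$
By Lemma \ref{nested}, the three open sets removed from $\D$ are disjoint, and $T_{r,s,t}$ contains $\gamma_{r,s}$, $\gamma_{s,t}$ and $\gamma_{t,r+L}$. We call these geodesics the sides of $T_{r,s,t}$. Together with the restrictions of $D$ and $\Vol$, they make it a decorated space. Two consequences of the previous section will be used.

\begin{itemize}
\item[(T1)] We have $(T_{r,s,t},C_{r,s},C_{s,t})=\Phi_{s-r}(C_{r,t})$, for a mapping $\Phi_{s-r}$ that does not depend on $L$. Indeed, Lemma \ref{nested} shows how to find the two geodesics $\gamma_{r,s},\gamma_{s,t}$ and the two sets $O_{r,s},O_{s,t}$ inside the decorated space $C_{r,t}$.

\item[(T2)] Conversely, $C_{r,t}$ is obtained by gluing $C_{r,s}$ and then $C_{s,t}$ to the corresponding sides of $T_{r,s,t}$. This follows from Proposition \ref{cut}, since $T_{r,s,t}\subset C^*_{r,s}$ and $T_{r,s,t}\cup C_{r,s}\subset C^*_{s,t}$.
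\end{itemize}

The next proposition is the key step. Given $\ell_1,\ell_2,\ell_3>0$, we take $L=\ell_1+\ell_2+\ell_3$, $s=\ell_1$ and $t=\ell_1+\ell_2$, and we write $T=T_{0,s,t}$, $C_1=C_{0,s}$, $C_2=C_{s,t}$, $C_3=C_{t,L}$. The lengths of the sides of $T$ are denoted by $a_1,a_2,a_3$, in the same order.

\begin{proposition}\label{triangle}
There is a $\sigma$-finite measure $\T$ on decorated spaces, not depending on $(\ell_1,\ell_2,\ell_3)$, such that, for all measurable $G,F_1,F_2,F_3\ge0$,
\begin{equation}\label{triformula}
Z^0_L\;\E_L\Big[G(T)\prod_{i=1}^3F_i(C_i)\Big]=\int\T(\dd T)\,G(T)\prod_{i=1}^3q^0_{\ell_i}(a_i)\,Q_{\ell_i,a_i}(F_i).
\end{equation}
For every $\kappa\ge0$, the image of $e^{-\mu\Vol(T)}\,\T(\dd T)$ under $T\mapsto(a_1,a_2,a_3)$ has density $Y_\kappa$ with respect to Lebesgue measure.
\end{proposition}

\begin{proof}
The $a_i$ are a.s.\ positive, so we may define a measure $\T$, which a priori depends on $(\ell_1,\ell_2,\ell_3)$, by
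$$\T(G):=Z^0_L\;\E_L\Big[G(T)\prod_{j=1}^3q^0_{\ell_j}(a_j)^{-1}\Big].$$
Fix $i\in\{1,2,3\}$, and let $C_i^*$ be the cap opposite to $C_i$. Its arc length is $\ell^*=\sum_{j\ne i}\ell_j$. By (T1), the triangle $T$ and the caps $C_j$, $j\ne i$, are obtained from $C^*_i$ by a mapping that does not depend on $\ell_i$. Formula \eqref{cutformula} gives
$$\T(G)=\int_0^\infty\dd x\;q^0_{\ell^*}(x)\;Q_{\ell^*,x}\Big(G(T)\prod_{j\ne i}q^0_{\ell_j}(a_j)^{-1}\Big),$$
since the two factors $q^0_{\ell_i}(x)$ cancel. The right-hand side does not involve $\ell_i$. As this holds for each $i$, the measure $\T$ depends on none of the three lengths.

Formula \eqref{cutformula} also says that the conditional law of $C_i$ given $C_i^*$ is $Q_{\ell_i,a_i}$. In the left-hand side of \eqref{triformula}, we can therefore replace $F_i(C_i)$ by $Q_{\ell_i,a_i}(F_i)$, successively for $i=1,2,3$. This proves \eqref{triformula}.

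Let $\Theta$ be the image measure in the last assertion, and let $\Theta'$ be the measure with density $Y_\kappa$. Note that $\Vol(\D)=\Vol(T)+\sum_i\Vol(C_i)$, and that $a_1=d(0,s)$ and $a_3=d(0,t)$ are both distances from $\Gamma(0)$. Let $\beta$ be the Brownian loop in $\X_\kappa$. For bounded measurable $\phi\ge0$, we get
\begin{align*}
\int\phi(a_1,a_3)\prod_{i=1}^3q^\kappa_{\ell_i}(a_i)\,\dd\Theta
&=Z^0_L\;\E_L\big[\phi(d(0,s),d(0,t))\,e^{-\mu\Vol(\D)}\big]\\
&=Z^\kappa_L\;\E\big[\phi(\rho(o,\beta_s),\rho(o,\beta_t))\big]\\
&=\int\phi(a_1,a_3)\prod_{i=1}^3q^\kappa_{\ell_i}(a_i)\,\dd\Theta'.
\end{align*}
The first equality uses \eqref{triformula} and Lemma \ref{volume}(i), the second is Lemma \ref{volume}(ii), and the third is Lemma \ref{loop} with $n=3$.

Let $A$ be a compact rectangle in $(0,\infty)^2$, and take $\phi(a_1,a_3)=\mathbf 1_A(a_1,a_3)/(q^\kappa_{\ell_1}(a_1)q^\kappa_{\ell_3}(a_3))$. We obtain
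$$\int\mathbf 1_A(a_1,a_3)\,q^\kappa_{\ell_2}(a_2)\,\dd\Theta=\int\mathbf 1_A(a_1,a_3)\,q^\kappa_{\ell_2}(a_2)\,\dd\Theta'<\infty.$$
Since $\Theta$ does not depend on $\ell_2$, this holds for every $\ell_2>0$. Both measures are carried by $\{0<a_2\le a_1+a_3\}$, so $a_2$ is bounded when $(a_1,a_3)\in A$. By Lemma \ref{injective}, the restrictions of $\Theta$ and $\Theta'$ to $\{(a_1,a_3)\in A\}$ have the same $a_2$-marginal. As $A$ is arbitrary, $\Theta=\Theta'$.
\end{proof}

The case $\kappa=0$ of the proposition allows us to write
$$\T=\int\dd a\,\dd b\,\dd c\;Y_0(a,b,c)\;\T_{a,b,c},$$
where $\T_{a,b,c}$ is a probability measure on triangles with side lengths $(a,b,c)$. It is determined for Lebesgue-almost every triple satisfying the triangle inequalities.

\begin{definition}
A Brownian triangle with side lengths $(a,b,c)$ is a decorated space with law $\T_{a,b,c}$.
\end{definition}

By \eqref{triformula} and (P2), $\T_{a,b,c}$ is the conditional law of $T_{r,s,t}$ given its side lengths, whatever the perimeter and the three boundary points. Applying Proposition \ref{triangle} for rational $\kappa$ and using continuity, we get, for almost every $(a,b,c)$ and all $\kappa\ge0$,
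\begin{equation}\label{heron}
\T_{a,b,c}\big(e^{-\mu\Vol(T)}\big)=\frac{Y_\kappa(a,b,c)}{Y_0(a,b,c)}.
\end{equation}

\rem We have $\log(S(x)/x)=\kappa^2x^2/6-\kappa^4x^4/180+O(\kappa^6)$. The quantity
$$h^k+(h-a)^k+(h-b)^k+(h-c)^k-a^k-b^k-c^k$$
equals $0$ for $k=2$ and $12\,h(h-a)(h-b)(h-c)$ for $k=4$. So \eqref{heron} and Heron's formula show that the mean volume of a Brownian triangle is $\frac2{15}\mathcal A(a,b,c)^2$.

\begin{theorem}\label{construction}
Let $\tau$ be a triangulation with vertices $t_1,\dots,t_n$, and let $\beta$ be the Brownian loop of duration $L$ in $\R^5$. For $\{s,t\}\in\tau$, set $x_{\{s,t\}}=|\beta_s-\beta_t|$. Conditionally on $\beta$, choose independently:
\begin{itemize}
\item for each $i\in\{1,\dots,n\}$, a cap with arc length $\ell_i$ and chord length $x_{e_i}$;
\item for each face $(r,s,t)$, a Brownian triangle with side lengths $(x_{\{r,s\}},x_{\{s,t\}},x_{\{r,t\}})$.
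\end{itemize}
This collection has the same law as the collection of the caps $C_{t_i,t_{i+1}}$ and the triangles $T_{r,s,t}$ under $\P_L$.

Glue the two pieces adjacent to each chord of $\tau$ along the corresponding geodesics, matching the endpoints that represent the same vertex. The resulting space is a free Brownian disk with perimeter $L$, whose boundary curve $\Gamma$ is the concatenation of the boundary curves of the caps. The labels of the $i$-th cap are the distances from $\Gamma(t_i)$ in this disk.
\end{theorem}

\begin{proof}
We prove the first assertion by induction on $n$. For $n=2$, it follows from Proposition \ref{cut} and Lemma \ref{loop}.

Let $n\ge3$, let $(r,s,t)$ be an ear of $\tau$, and let $\tau'$ be obtained by deleting $s$. By (T1), we pass from the pieces of $\D$ associated with $\tau'$ to those associated with $\tau$ by replacing $C_{r,t}$ with $\Phi_{s-r}(C_{r,t})$. By the induction hypothesis, given the lengths of the chords of $\tau'$ and all the other pieces, $C_{r,t}$ has law $Q_{t-r,c}$ with $c=d(r,t)$.

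Now compare \eqref{cutformula} with \eqref{triformula}, taking the three arc lengths to be $s-r$, $t-s$ and $L-t+r$, and $F_3=1$. We find that, for almost every $c$, the image of $Q_{t-r,c}$ under $\Phi_{s-r}$ is
$$\int\dd a\,\dd b\;Y_0(a,b,c)\,\frac{q^0_{s-r}(a)\,q^0_{t-s}(b)}{q^0_{t-r}(c)}\;\;\T_{a,b,c}\otimes Q_{s-r,a}\otimes Q_{t-s,b}.$$
Exceptional values of $c$ do not matter, since $d(r,t)$ has a density. So the two new lengths have the conditional density \eqref{ear}, as they do for the Brownian loop. Given these lengths, the three new pieces have the required laws and are independent of each other and of the remaining pieces. This completes the induction.

The same induction, using Proposition \ref{cut} and (T2), shows that $\D$ is a.s.\ the gluing of its pieces. The second assertion therefore follows from the first one and (P1). The last assertion holds because each piece embeds isometrically in the gluing.
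\end{proof}

\rem The caps can be dispensed with altogether. Consider the infinite family of dyadic chords $\{jL2^{-k},(j+1)L2^{-k}\}$, $k\ge1$. Since $V(x)/\mu\to\frac25x^2$ as $\mu\to0$, we have $2\,\N_0(\sigma\mathbf 1_{\{W_*>-x\}})=\frac25x^2$, and hence
$$\E_L[\Vol(C_{0,\ell})]=\frac25\int_0^\ell\E_L[f(t)^2]\,\dd t\le3\ell^2.$$
The $2^k$ caps of generation $k$ thus have expected total volume at most $3L^22^{-k}$. So the union of the dyadic triangles has full volume, and it is dense because $\Vol$ has full support. The free Brownian disk is therefore the completion of a gluing of conditionally independent Brownian triangles, with side lengths given by the dyadic increments of $\beta$.

\medskip
We come to the identity announced in the introduction. Let $\P^\kappa_L$ be the probability measure whose density with respect to $\P_L$ is proportional to $\exp(-\frac12\kappa^4\,\Vol(\D))$. In particular, $\P^0_L=\P_L$.

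\begin{theorem}\label{main}
Let $\kappa\ge0$ and $L>0$, and let $\beta$ be the Brownian loop of duration $L$ in $\X_\kappa$. Let $\mathcal C$ be a family of chords of $\R/L\mathbb Z$. The finite-dimensional distributions of $(d(s,t))_{\{s,t\}\in\mathcal C}$ under $\P^\kappa_L$ coincide with those of $(\rho(\beta_s,\beta_t))_{\{s,t\}\in\mathcal C}$ if and only if no two chords of $\mathcal C$ cross.
\end{theorem}

\begin{proof}
Suppose first that $\mathcal C$ is non-crossing. It is enough to treat the case where $\mathcal C$ is a triangulation $\tau$. By Theorem \ref{construction}, the lengths $(x_e)_{e\in\tau}$ of its chords have density \eqref{density}, with $\kappa=0$, under $\P_L$. The volume of $\D$ is the sum of the volumes of the pieces, which are independent given these lengths. By Lemma \ref{volume}(i) and \eqref{heron},
$$\E_L\big[e^{-\mu\Vol(\D)}\,\big|\,(x_e)_{e\in\tau}\big]
=\prod_{i=1}^n\frac{q^\kappa_{\ell_i}}{q^0_{\ell_i}}(x_{e_i})\prod_{\text{faces }(r,s,t)}\frac{Y_\kappa}{Y_0}\big(x_{\{r,s\}},x_{\{s,t\}},x_{\{r,t\}}\big).$$
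Hence the density of the lengths under $\P^\kappa_L$ is proportional to \eqref{density}, and therefore equal to it. Lemma \ref{loop} gives the result.

Conversely, suppose that $\mathcal C$ contains $\{s_1,s_3\}$ and $\{s_2,s_4\}$, with $0\le s_1<s_2<s_3<s_4<L$. The geodesic $\gamma_{s_2,s_4}$ goes from $C_{s_1,s_3}$ to $C^*_{s_1,s_3}$, so it meets $\gamma_{s_1,s_3}$. Consequently,
\begin{equation}\label{crossing}
\max_{j=2,3,4}d(s_1,s_j)\le d(s_1,s_3)+d(s_2,s_4).
\end{equation}
The three chords $\{s_1,s_j\}$ do not cross, so the first part of the proof yields
$$\P^\kappa_L\big(d(s_1,s_3)\le\ve,\ d(s_2,s_4)\le\ve\big)\le\P\Big(\max_{j=2,3,4}\rho(\beta_{s_1},\beta_{s_j})\le2\ve\Big)=O(\ve^{15})$$
as $\ve\to0$. The last estimate holds because the heat kernel at a fixed time is bounded and small balls have volume of order $\ve^5$. On the other hand, the heat kernel is positive and continuous, so there is $\delta>0$ such that
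$$\P\big(\rho(\beta_{s_1},\beta_{s_3})\le\ve,\ \rho(\beta_{s_2},\beta_{s_4})\le\ve\big)\ge\delta\,\ve^{10}$$
for all small $\ve$. The two laws are therefore different.
\end{proof}

\rem As $\kappa$ is arbitrary, Theorem \ref{main} determines the joint law under $\P_L$ of the volume and the distances along any non-crossing family. The joint law of the distances along two crossing chords is not determined by our arguments.

\section{Boundary distances in the Brownian half-plane}\label{sec:half}

Caraceni and Curien \cite{CC} defined the Brownian half-plane by a construction analogous to that of $\D$, with a two-sided five-dimensional Bessel process in place of the bridge. By \cite[Theorem 17]{LG}, this agrees with the definition in \cite{GM}. The boundary is parametrized by $\R$, and we write $d_\infty(s,t)$ for the distance between the boundary points with parameters $s$ and $t$. Chords of $\R$ and their crossings are defined as on the circle.

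\begin{corollary}\label{halfplane}
Let $(B_t)_{t\in\R}$ be $\sqrt3$ times a standard two-sided Brownian motion in $\R^5$, and let $\mathcal C$ be a family of chords of $\R$. Then $(d_\infty(s,t))_{\{s,t\}\in\mathcal C}$ and $(|B_s-B_t|)_{\{s,t\}\in\mathcal C}$ have the same finite-dimensional distributions if and only if no two chords of $\mathcal C$ cross.
\end{corollary}

\begin{proof}
For every $\delta>0$, the proof of \cite[Lemma 18]{LG} provides $\ve,\eta>0$ and a coupling of the half-plane with the disk of perimeter $1$ such that the following holds with probability at least $1-\delta$: we have $d(s,t)=d_\infty(s,t)$ for all $s,t\in[-\eta,\eta]$ with $d_\infty(0,s)\vee d_\infty(0,t)\le\ve$. By scaling, the finite-dimensional distributions of $d$ under $\P_L$ converge to those of $d_\infty$ as $L\to\infty$. The finite-dimensional distributions of the $L$-periodic extension of the Brownian loop in $\R^5$ converge to those of $B$. The case $\kappa=0$ of Theorem \ref{main} now gives the identity for non-crossing families. Inequality \eqref{crossing} passes to the limit, and the converse follows as in the proof of that theorem.
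\end{proof}

For instance, let $r<s<t$, and draw the Euclidean triangle with side lengths $d_\infty(r,s)$, $d_\infty(s,t)$ and $d_\infty(r,t)$. The angle between the first two sides is independent of their lengths, and has density $\frac34\sin^3\theta$ on $[0,\pi]$.

\end{document}
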